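\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section} \numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Si}{\Sigma}
\newcommand{\ov}{\overline}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\PSL}{\mathrm{PSL}_2(\C)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\Tw}{Tw}

\begin{document}
\title[Harmonic maps between surfaces]{An existence theorem for harmonic maps \\
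between surfaces with arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Si$ be any closed Riemann surface of genus $g\geqslant 2$ and let $S^2$
carry any smooth metric. We prove that each degree $D$ with $|D|\leqslant g-1$
is represented by infinitely many harmonic maps $\Si\to S^2$. This settles the
existence problem for harmonic maps from a closed orientable surface to a closed
surface: for all metrics, the only homotopy classes without a harmonic
representative are those excluded by the theorem of Eells and Wood.
\end{abstract}

\maketitle

\section{Introduction}

Every free homotopy class of loops in a closed Riemannian manifold $(N,h)$
contains a closed geodesic, whatever the metric. The corresponding question in
dimension two is whether a homotopy class of maps from a closed Riemann surface
$\Si$ to $N$ contains a \emph{harmonic map}, that is, a critical point of
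\[
E(u)=\frac12\int_\Si|\nabla u|^2\,dA .
\]
The answer is affirmative if $\pi_2(N)=0$, see \cite{lem1}, \cite{su}. Sacks and
Uhlenbeck proved this by minimizing a perturbed functional, equivalent to
$\frac12\int_\Si(2+|\nabla u|^2)^\al\,dA$, and letting $\al\searrow1$.

For $N=S^2$ bubbles may form and the homotopy class may be lost. At low energy
this is well understood when the target is round. If $\Si$ is the round sphere,
the gap theorems of Lamm, Malchiodi and Micallef \cite{lmm1}, \cite{lmm2} say
that, in degree one and below energy $12\pi$, the approximation finds only
rotations. If $\Si$ has positive genus, the minimizers of degree one always
concentrate, in a way described precisely by Sharp \cite{sharp}. Some classes
really are empty, because of the following theorem.

\begin{theorem}\label{t:ew} (\cite{ew})
Let $\Si$ have genus $g$ and let $h$ be any metric on $S^2$. A harmonic map
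$\Si\to(S^2,h)$ of degree $D$ with $|D|\geqslant g$ is holomorphic or
antiholomorphic.
\end{theorem}

For instance, a torus has no harmonic map of degree one to any $(S^2,h)$. In the
remaining degrees Lemaire constructed examples with the help of symmetries.

\begin{theorem}\label{t:lem} (\cite{lem2})
If $|D|\leqslant g-1$, then some Riemann surface of genus $g$ admits a
non-holomorphic harmonic map of degree $D$ to the round sphere.
\end{theorem}

We refer to \cite[\S 11]{el} for a survey and to \cite{aj} for further examples of
degree zero. These results leave open the case $0<|D|\leqslant g-1$ when the
conformal structure and the target metric are \emph{given}. Minimization does
not help there: the infimum of $E$ is attained only by holomorphic or
antiholomorphic maps, and in degree one there are none. Our main result covers
all these cases, with no assumption of symmetry, curvature or genericity.

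In conformal coordinates, with $h=\rho^2|dw|^2$, the \emph{Hopf differential} of
$u$ is $\Hopf(u)=\rho^2(u)\,u_z\ov{u_{\bar z}}\,dz^2$. If $u$ is harmonic, it
belongs to the space $Q$ of holomorphic quadratic differentials on $\Si$, on
which we use the norm $\|q\|=\int_\Si|q|$.

\begin{theorem}\label{t:main}
Let $\Si$ be a closed Riemann surface of genus $g\geqslant2$, let $h$ be a smooth
metric on $S^2$ and let $|D|\leqslant g-1$. Then there are harmonic maps
$u_j\colon\Si\to(S^2,h)$ of degree $D$ with
\[
E(u_j)\to\infty,\qquad 0<\|\Hopf(u_j)\|\to0 .
\]
They can be chosen so that $\Hopf(u_j)/\|\Hopf(u_j)\|$ converges to any
prescribed unit vector of $Q$.
\end{theorem}

This leads to a complete answer for orientable domains. We count tori as
hyperelliptic.

\begin{theorem}\label{t:class}
Let $\Si$ be a closed Riemann surface of genus $g\geqslant0$ and let $(N,h)$ be a
closed Riemannian surface. A homotopy class of maps $\Si\to N$ contains no
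harmonic map if and only if $\Si$ is hyperelliptic of odd genus, the universal
cover of $N$ is $S^2$, and the maps in the class lift to maps $\Si\to S^2$ of
degree $\pm g$.
\end{theorem}

In particular the answer does not depend on $h$.

To prove Theorem \ref{t:main} we cut $\Si$ along closed trajectories of a
Jenkins--Strebel differential $\ph$. On the pieces we place holomorphic and
antiholomorphic maps of very large degree, whose degrees almost cancel. Two such
maps interact exponentially weakly across an annulus of \emph{fixed} modulus.
This provides a small parameter although $\Si$ does not degenerate. The problem
then reduces to finding a critical point of a function of the values taken
along the cuts. That function depends on $h$ and may be arbitrarily degenerate.
However, if the Hopf differential is nearly an \emph{imaginary} multiple of
$\ph$, its leading term is M\"obius invariant and independent of $h$, and it has
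a nondegenerate critical orbit given by a rigid polyhedron. The metric only
determines a position on this orbit, through a maximum problem.

The use of spheres joined by necks under balancing conditions goes back to
Kapouleas \cite{kap}, and the matching of boundary data is in the spirit of
Mazzeo and Pacard \cite{mp}. In those constructions the conformal structure
degenerates. The bilinear form \eqref{eq:B} is the one used by Forni \cite{forni}
in the study of the Teichm\"uller flow, and \eqref{eq:W} is a master function of
the kind considered in \cite{sv}.

We do not treat non-orientable domains: there the Hopf differential cannot be an
imaginary multiple of $\ph$. It would also be interesting to know the least
energy of a harmonic map of degree one on a given surface.

\section{Choice of a quadratic differential}\label{s:qd}

Let $Q_0\subset Q$ be the set of differentials with simple zeros. It is the
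complement of an algebraic hypersurface. For $\ph\in Q_0$ let $\hat\Si$ be the
double cover on which $\sqrt\ph$ is defined, and let $\cH$ be the anti-invariant
part of $H_1(\hat\Si;\R)$. These spaces are identified for nearby $\ph$. The map
$\psi\mapsto\psi/\sqrt\ph$ is an isomorphism from $Q$ onto the anti-invariant
holomorphic $1$-forms. Define $\ft(\ph)\in\cH$ by
\[
\oint_{\ft(\ph)}\vartheta=\frac12\int_{\hat\Si}\vartheta\wedge\Im\sqrt\ph
\quad\text{for all closed anti-invariant $1$-forms }\vartheta .
\]
A holomorphic form is determined by the imaginary parts of its periods, so $\ft$
is a local diffeomorphism.

We use the theorem of Hubbard and Masur \cite{hm}: the map sending $\ph$ to its
horizontal measured foliation $\mathcal F_\ph$ is a homeomorphism from $Q$ onto
the space of measured foliations. If $\mathcal F_\ph=\sum t_i\gamma_i$ is a
weighted system of disjoint simple closed curves, then $\ph$ is a
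\emph{Jenkins--Strebel differential}. This means that the complement of its
critical graph consists of flat cylinders
\[
C_i=\{z=x+iy\in\C/\ell_i\Z:\ 0<y<t_i\},\qquad \ph=dz^2,
\]
with core curves $\gamma_i$. If moreover $\ph\in Q_0$, the lifts of $\gamma_i$
define a class $\hat\gamma_i\in\cH$ with $\oint_{\hat\gamma_i}\sqrt\ph=\ell_i$,
and $\ft(\ph)=\sum t_i\hat\gamma_i$. We write
\[
\tau_i(\psi)=\oint_{\hat\gamma_i}\frac{\psi}{\sqrt\ph},\qquad
\langle\psi\rangle=\int_\Si\frac\psi\ph\,|\ph|=\sum_i t_i\tau_i(\psi).
\]

\subsection{A nondegeneracy lemma}
For $\ph\in Q_0$ consider the symmetric form
\begin{equation}\label{eq:B}
B_\ph(q,\psi)=\int_\Si\frac{q\,\psi}{\ph^2}\,|\ph|,\qquad q,\psi\in Q .
\end{equation}

\begin{lemma}\label{l:B}
$B_\ph$ is nondegenerate for $\ph$ in an open dense subset of $Q_0$.
\end{lemma}

\begin{proof}
Near $\ph_0\in Q_0$ put
$\Phi(\ph,\ph')=\frac i4[\sqrt\ph]\cup\ov{[\sqrt{\ph'}]}$. This function is
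holomorphic in $\ph$ and antiholomorphic in $\ph'$, and $\Phi(\ph,\ph)=\|\ph\|$.
Hence its Hessian in the first variable equals $-\frac14B_\ph$ on the diagonal.
Suppose that $\det B_\ph=0$ near $\ph_0$. By polarization, the holomorphic
function $\Phi:=\Phi(\cdot,\ph_0)$ then has degenerate Hessian near $\ph_0$.

Work near a point $\ph$ where $\Phi''$ has maximal rank and $\Phi(\ph)\neq0$.
Let $X$ be a vector field in $\ker\Phi''$. Differentiating $\Phi''(X,X)=0$ gives
$\Phi'''(X,X,\cdot)=0$. Differentiating $\Phi''(X,\cdot)=0$ along $X$ then gives
$\partial_XX\in\ker\Phi''$. So the fibres of $d\Phi$ are open subsets of affine
spaces, and $d\Phi$ is constant along a line $\ph+sq$ with $q\neq0$. By homogeneity,
\[
d\Phi_{\ph+sq}(\ph)=d\Phi_\ph(\ph)=\tfrac12\Phi(\ph)\neq0 .
\]
The left side is a fixed linear combination of periods of $\ph/\sqrt{\ph+sq}$.
Continue it analytically along a ray $s\to\infty$ on which $\ph+sq\in Q_0$. We
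get a contradiction by showing that every period tends to zero.

Outside small discs around the zeros of $q$, a cycle can be kept fixed for large
$s$, and the integrand tends to zero uniformly. In such a disc the integrand is
$\sqrt\ph/\sqrt{1+sq/\ph}$. If $q/\ph$ does not vanish at the centre, the same
argument applies. Otherwise $q/\ph=z^n$ in a suitable coordinate, and the roots
of $1+sz^n$ move radially to $0$. The transported cycle can then be taken to
consist of a fixed number of radial segments avoiding the rays of these roots,
and of fixed arcs rescaled by $|s|^{-1/n}$. On it $|1+sz^n|$ is bounded below, and
the integral tends to zero by dominated convergence.
\end{proof}

\subsection{Long and almost parallel cylinders}
Let $\gamma_1,\dots,\gamma_{3g-3}$ be a pants decomposition of $\Si$ and let
$K_i\in\{1,2\}$. Let $\sigma$ be a simple closed curve whose intersection numbers
$\iota_i=i(\gamma_i,\sigma)$ are positive. Assume that the Jenkins--Strebel
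differential $\ph_\sigma$ of norm one with the single core curve $\sigma$ belongs
to the set in Lemma \ref{l:B}. Denote by $\Tw$ the Dehn twist about $\sigma$.

Let $\ph=\ph_k$ be the Jenkins--Strebel differential of norm one with core curves
$\Tw^k\gamma_i$ and heights of the form $t_i=2dK_i$, where $d=d_k>0$. Put
$\ka_i=2d\ell_i$, so that $\sum K_i\ka_i=1$. In the rest of this section constants
are independent of $k$.

\begin{lemma}\label{l:twist}
As $k\to\infty$ we have $\ph_k\to\ph_\sigma$, $C^{-1}\leqslant kd\leqslant C$,
$\ka_i\to\iota_i/\sum K_j\iota_j$, and
\begin{equation}\label{eq:align}
\tau_i(\psi)=\ell_i\langle\psi\rangle+O(\|\psi\|).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta$ be a simple closed curve. The number $i(\mathcal F_\ph,\beta)$ is the
sum of $|\Im\int\sqrt\ph|$ over the saddle connections in a geodesic
representative of $\beta$. For $\ph$ near $\ph_\sigma$ only finitely many homology
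classes of saddle connections occur. So this continuous function of $\ft(\ph)$
agrees at each point with one of finitely many linear functions, and is
piecewise linear. Finitely many curves $\beta_j$ determine a measured foliation
\cite{flp}, and an injective piecewise linear map expands distances from a given
point by at least a constant factor. Thus, near $\ph_\sigma$,
\begin{equation}\label{eq:PL}
|\ft(\ph)-\ft(\ph_\sigma)|\leqslant
C\max_j|i(\mathcal F_\ph,\beta_j)-i(\mathcal F_{\ph_\sigma},\beta_j)|.
\end{equation}

Let $t_\sigma$ be the height of the cylinder of $\ph_\sigma$. Consider all the
foliations $\sum t_i\Tw^k\gamma_i$ with $t_i>0$ and $k\sum t_i\iota_i=t_\sigma$. By
\cite[Proposition 3.4]{fm},
\[
|i(\Tw^k\gamma_i,\beta)-k\,\iota_i\, i(\sigma,\beta)|\leqslant i(\gamma_i,\beta).
\]
Hence the corresponding differentials tend to $\ph_\sigma$ uniformly in $t$, and
\eqref{eq:PL} gives $|\sum t_i\hat\gamma_i-t_\sigma\hat\sigma|\leqslant C/k$. The
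classes $\hat\gamma_i$ of the core curves do not depend on $t$, by continuity.
Letting $t$ tend to a vertex of the simplex we obtain
$\hat\gamma_i=k\iota_i\hat\sigma+O(1)$.

Therefore $\tau_i(\psi)=k\iota_i\tau_\sigma(\psi)+O(\|\psi\|)$, where
$\tau_\sigma(\psi)=\oint_{\hat\sigma}\psi/\sqrt\ph$. The choice $\psi=\ph$ gives the
claims about $d$ and $\ka_i$, and it follows that
$\tau_i(\psi)=\ell_i\tau_\sigma(\psi)/\tau_\sigma(\ph)+O(\|\psi\|)$. Multiplying by
$t_i$ and summing, we get
$\langle\psi\rangle=\tau_\sigma(\psi)/\tau_\sigma(\ph)+O(\|\psi\|/k)$. This proves
\eqref{eq:align}.
\end{proof}

We shall need the function $e^{i\nu z}$ to be single valued on every cylinder.

\begin{lemma}\label{l:round}
For each large $k$ there are a sequence $\nu\to\infty$ and Jenkins--Strebel
differentials $\ph^\nu\to\ph$ on $\Si$, with the same core curves, whose
circumferences and heights are
\[
2\pi N_i/\nu\quad\text{with $N_i$ odd},\qquad 2dK_i+(\eta_i+o(1))/\nu .
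\]
The numbers $\eta_i$ satisfy $|\sum\eta_i\tau_i(\psi)|\leqslant C\|\psi\|$.
\end{lemma}

\begin{proof}
The classes $\hat\gamma_i$ are linearly independent, since the heights are locally
determined by $\ft(\ph)$. A variation $\dot t$ of the heights produces variations
$\dot\ph$ and $\dot\ell$. With $\vartheta=\dot\ph/(2\sqrt\ph)$ we have
\begin{equation}\label{eq:gram}
\sum\dot t_i\dot\ell_i=\frac12\int_{\hat\Si}\Re\vartheta\wedge\Im\vartheta
\geqslant C^{-1}\Big|\sum\dot t_i\hat\gamma_i\Big|^2 .
\end{equation}
So $t\mapsto\ell$ is a local diffeomorphism.

The classes in $\cH^*$ that are odd integers on every $\hat\gamma_i$ contain a
translate of twice the lattice of integral classes. This lattice does not depend
on $k$. So one such class lies within distance $C$ of
$\frac\nu{2\pi}[\Re\sqrt\ph]$. Let $N_i$ be its values. Then
$2\pi N_i/\nu=\ell_i+\varsigma_\nu(\hat\gamma_i)/\nu$ with
$|\varsigma_\nu|\leqslant C$. Pass to a sequence along which
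$\varsigma_\nu\to\varsigma$. The inverse function theorem gives $\ph^\nu$, and
$\dot t=\eta$ corresponds to $\dot\ell_i=\varsigma(\hat\gamma_i)$. Now
\eqref{eq:gram} yields $|\sum\eta_i\hat\gamma_i|\leqslant C$.
\end{proof}

\subsection{An equation for the Hopf differential}
Our Hopf differentials will be small multiples of $q=e^\omega(\ph+\chi)$, where
$\omega\in\C$, $\chi\in Q$ and $\langle\chi\rangle=0$. They will be determined by
an equation of the form
\begin{equation}\label{eq:q}
\sum_iK_i\oint_{\hat\gamma_i}\Big(\omega+\log\big(1+\frac\chi\ph\big)\Big)
\frac\psi{\sqrt\ph}=\sum_i(H_i-\eta_i)\tau_i(\psi)\quad\text{for all }\psi\in Q,
\end{equation}
where $H\in\C^{3g-3}$ and the integrals are taken along the central circles of the
cylinders.

\begin{lemma}\label{l:q}
Let $H$ range over a fixed ball. For large $k$, equation \eqref{eq:q} has a
nondegenerate solution which depends holomorphically on $H$ and satisfies
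\[
\omega(H)=\sum\ka_iH_i+O(1/k),\qquad \chi(H)=O(1/k)
\]
in $C^1$. Moreover $|\chi/\ph|\leqslant Ck^{-1/3}$ at all points whose flat
distance from the critical graph is at least $d/2$.
\end{lemma}

\begin{proof}
At the points just mentioned $|\chi/\ph|\leqslant Cd^{-2/3}\|\chi\|$, because the
zeros of $\ph_\sigma$ are simple. Multiply \eqref{eq:q} by $2d$. The left side
becomes $B_\ph(\omega\ph+\chi,\psi)$ plus a remainder. Average the remainder over
the circles $d/2\leqslant y\leqslant t_i-d/2$. For $\|\chi\|=O(1/k)$ this bounds it
by
\[
Cd^{-2/3}\|\chi\|\int_\Si\frac{|\chi||\psi|}{|\ph|}=O(k^{-4/3})\|\psi\| .
\]
By Lemmas \ref{l:twist} and \ref{l:round}, the right side becomes
$B_\ph\big((\sum\ka_iH_i)\ph,\psi\big)+O(\|\psi\|/k)$. The forms $B_\ph$ are
uniformly invertible. The claim follows from the contraction principle and
Cauchy's estimates.
\end{proof}

\section{The building blocks and their positions}\label{s:blocks}

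\subsection{Rational maps with three critical points}
Take the component of the critical graph belonging to one pair of pants, and
attach half-infinite cylinders $D_0,D_1,D_\infty$ to it. The result is
$\C\setminus\{0,1\}$ with the differential
\begin{equation}\label{eq:pants}
\ph=-\frac{\mathcal D(s)\,ds^2}{4\pi^2s^2(s-1)^2},\qquad
\mathcal D(s)=\ell_\infty^2s^2+(\ell_1^2-\ell_0^2-\ell_\infty^2)s+\ell_0^2 .
\end{equation}
On $D_j$ we use a flat coordinate $z$ with $\Im z>0$.

\begin{lemma}\label{l:pants}
Suppose that $\ell_j=2\pi N_j/\nu$ with $N_j$ odd, and that as $\nu\to\infty$ the
$\ell_j$ converge to numbers satisfying the strict triangle inequalities. There is
a rational function $f$ of degree $\frac12(N_0+N_1+N_\infty-1)$ which fixes
$0,1,\infty$, has local degrees $N_j$ there, and has no other critical points. On
$D_0,D_1,D_\infty$ respectively, the functions $f$, $1-f$, $1/f$ have the form
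\[
\exp\big(i\nu z+c_j+O(1/\nu)\big),
\]
locally uniformly. The $c_j$ are constants, and $|\Re c_j|$ has a bound which is
locally uniform in the ratios of the $\ell_j$. On compact subsets of
$\C\setminus\{0,1\}$ the spherical derivative of $f$ is $O(\nu)$.
\end{lemma}

\begin{proof}
Define integers $a,b,c$ by $N_0=a+c+1$, $N_1=b+c+1$, $N_\infty=a+b+1$. We use the
classical Schwarz triangle function
\[
f(s)=\int_0^sp\,dt\Big/\int_0^1p\,dt,\qquad p=t^a(t-1)^b(t-s)^c .
\]
It has the stated local degrees, and its degree is at most $a+b+c+1$. By the
Riemann--Hurwitz formula equality holds and there are no other critical points.
The functions $1-f(1-s)$ and $1/f(1/s)$ are given by the same formula with $a,b,c$
permuted, so it is enough to consider $D_0$. Comparing poles, we see that the
Schwarzian derivative is
\begin{equation}\label{eq:schw}
\{f,s\}\,ds^2=\tfrac12\nu^2\ph+\ph_1,
\end{equation}
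where $\ph_1$ is a fixed differential with double poles at $0,1,\infty$.

Near $0$ we have $f(s)\sim\pm Ls^{N_0}$ with
$L=\frac{a!\,c!\,(a+b+c+1)!}{b!\,(a+c)!\,(a+c+1)!}$. Stirling's formula gives
$\log L=\Lambda(a,b,c)+O(1)$, where
\[
\Lambda=a\log a+c\log c+(a+b+c)\log(a+b+c)-b\log b-2(a+c)\log(a+c).
\]
This function is homogeneous of degree one.

We compare $L$ with the conformal radius $r_0$ of $D_0\cup\{0\}$. In this
paragraph replace $a,b,c$ by the positive numbers with $a+c=\ell_0$, $b+c=\ell_1$,
$a+b=\ell_\infty$. The critical points $t_\pm$ of $\log p$ solve
\[
(a+b+c)t^2-\big((a+b)s+a+c\big)t+as=0,
\]
an equation with discriminant $\mathcal D(s)$. Let $t_-$ be the root vanishing at
$s=0$. The function $I=\log p(t_-)-\log p(t_+)$ satisfies
\[
I'(s)=\frac c{t_+-s}-\frac c{t_--s}=\pm\frac{\sqrt{\mathcal D(s)}}{s(s-1)} .
\]
Also $\Re I$ vanishes at a zero of $\mathcal D$ on $\partial D_0$. Thus
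$\Re I=-2\pi\Im z$ on $D_0$. As $s\to0$ we have $\Re I=\ell_0\log|s|+\Lambda+o(1)$,
so $\log r_0=-\Lambda/\ell_0$. Consequently $L^{-1/N_0}=r_0(1+O(1/N_0))$.

The only critical value of $f$ in the unit disc is $0$. So there is a univalent map
$S$ from that disc to $\C\setminus\{1\}$ with $S(0)=0$ and
$f(S(\zeta))=\zeta^{N_0}$, and $|S'(0)|=L^{-1/N_0}$. These maps form a compact
family. The chain rule for the Schwarzian and \eqref{eq:schw} give
\[
S^*\ph=-(\ell_0/2\pi)^2\big(1+O(\nu^{-2})\big)\,d\zeta^2/\zeta^2
\]
locally uniformly. The Riemann map $S_0$ of $D_0\cup\{0\}$ satisfies the same
equation without the error. So every limit of $S$ agrees with the limit of $S_0$
up to a rotation, and $S_0^{-1}(S(\zeta))=\mu\zeta(1+O(\nu^{-2}))$ with
$|\mu|=1+O(1/N_0)$. Inverting and taking the $N_0$-th power gives the asymptotic
formula.

If the last claim failed, rescaling at a scale $o(1/\nu)$ would produce a
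non-constant meromorphic limit on $\C$. By \eqref{eq:schw} it would be a M\"obius
map. Then the complement of a small disc $\Delta$, containing at most one critical
value, would lift univalently under $f$. The adjacent component of
$f^{-1}(\Delta)$ would be a disc mapped with degree one. This gives $\deg f=1$, a
contradiction.
\end{proof}

\subsection{Configurations}\label{ss:conf}
Start with the triangulation of the sphere by two triangles. Subdivide a face into
three by a new vertex, and do this $g-2$ times. The dual graph is trivalent with
$2g-2$ vertices. We use a pants decomposition $\{\gamma_i\}$ of $\Si$ with this
dual graph. Give the pairs of pants signs $\ep_v=\pm1$ with
\begin{equation}\label{eq:signs}
\sum_{\text{pants}}\ep_v=-2D .
\end{equation}
This is possible precisely because $|D|\leqslant g-1$.

Put $K_i=1$ if the two pairs of pants adjacent to $\gamma_i$ have opposite signs,
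and $K_i=2$ otherwise. Cut $\Si$ along $K_i$ parallel copies of each $\gamma_i$,
which we call \emph{necks}. The resulting \emph{pieces} $v$ are pairs of pants and
annuli. Give each annulus the sign opposite to that of its neighbours. Then every
neck separates a positive piece from a negative one.

A \emph{configuration} $P$ assigns a point $P_n\in\C$ to each neck $n$, in such a
way that the points $p_j$ belonging to any one piece are distinct. For an annulus
and for a pair of pants respectively, set
\[
a_1=p_2-p_1,\qquad a_1=\frac{(p_1-p_2)(p_1-p_3)}{p_2-p_3},
\]
and define the other $a_j$ by cyclic permutation. Each neck thus receives two
numbers $a_n^\pm$, one from each adjacent piece.

Identify $(S^2,h)$ conformally with $\C\cup\{\infty\}$. For $m\in\PSL$ write
$m^*h=\rho_m^2|dw|^2$, and define
\begin{equation}\label{eq:H}
H_i(m,P)=\sum_{n\parallel\gamma_i}
\Big(\log\rho_m^2(P_n)+\log a_n^++\ov{\log a_n^-}\Big).
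\end{equation}
We let $P$ vary only in a small slice through a configuration $P^0$, obtained by
fixing the three points of one pair of pants. Hence the logarithms are single
valued. The map $(m,P)\mapsto(mP_n)_n$ is a diffeomorphism onto an open subset of a
product of spheres.

\subsection{A stable critical point}
Fix nearly equal weights $\ka_i^0>0$ such that $\sum K_i\ka^0_i=1$ and
$\ka_1^0/\ka_2^0$ is irrational.

\begin{proposition}\label{p:block}
There are a configuration $P^0$, a compact set $\cB$ of pairs $(m,P)$ and a number
$\theta\in\R$ with the following property. Every smooth function which is
sufficiently close in $C^1(\cB)$ to
\[
\mathcal G=\Re\exp\Big(i\theta+\sum\ka_i^0H_i\Big)
\]
has a critical point in $\cB$. One can arrange that
$\theta+\Im\sum\ka^0_iH_i$ is as close to $\pi/2$ on $\cB$ as desired.
\end{proposition}

\begin{proof}
We drop the superscript from $\ka^0$ and give each neck the weight of its curve.
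Then $\Im\sum\ka_iH_i=\Im\cW(P)$, where
\begin{equation}\label{eq:W}
\cW=\sum_v\ep_v\cW_v,\qquad \cW_v=\sum_j\ka_j\log a_j .
\end{equation}
The function $\cW$ is holomorphic and involves neither $m$ nor $h$.

\emph{Step 1: a critical point of $\cW$.} View $\mathfrak{sl}_2(\C)$ as the space
of vector fields $Y(w)\partial_w$ with $Y$ a polynomial of degree at most two. For
a piece $v$ put $x_j=\partial\cW_v/\partial p_j$ and define
$X_{v,j}\in\mathfrak{sl}_2(\C)^*$ by
\[
X_{v,j}(Y)=x_jY(p_j)-\ka_jY'(p_j).
\]
The derivative of $\log(p-p')$ along $Y$ is $\frac12(Y'(p)+Y'(p'))$. It follows that
\begin{equation}\label{eq:closing}
\sum_jX_{v,j}=0,
\end{equation}
and also that $d\cW$ annihilates the M\"obius directions. The values $Y(p_j)$ can be
prescribed freely, so \eqref{eq:closing} determines the $x_j$ from the $p_j$.

Evaluated on $1,w,w^2$, the functional $X_{v,j}$ has the components
\[
(X^0,X^1,X^2)=(x,\ xp-\ka,\ xp^2-2\ka p).
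\]
Thus $(p,x)$ are coordinates on the quadric $(X^1)^2-X^0X^2=\ka^2$, minus a line
corresponding to $p=\infty$. This quadratic form identifies
$\mathfrak{sl}_2(\C)^*$ with complexified Euclidean space, and $\PSL$ with
$SO(3,\C)$. The equation $\partial\cW/\partial P_n=0$ says that the two functionals
$X_{v,j}$ at the neck $n$ agree. So at a critical point the vectors $\ep_vX_{v,j}$
form a $\C^3$-valued flow on the dual graph. Equivalently, they are the edge vectors
of a realization of our triangulation in $\C^3$ with squared edge lengths $\ka_i^2$.

Conversely, such a realization defines points $p_j$, which are finite after a
rotation. The points of one piece are distinct. Otherwise, applying
\eqref{eq:closing} to a field $Y$ with simple zeros at all of them would give a
relation $\ka_1+\ka_2\pm\ka_3=0$, up to order, or $2\ka_1=0$. Hence the realization
gives a critical point of $\cW$.

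Realize the triangulation in $\R^3$ by starting from a triangle and erecting a
nearly regular tetrahedron at each subdivision. Let $P^0$ be the corresponding
critical point. The three edges at each new vertex are linearly independent. By
induction, every complex first-order deformation preserving the edge lengths is an
infinitesimal motion. A vector in the kernel of the Hessian of $\cW$ gives such a
deformation, so it is a M\"obius direction. Thus $P^0$ is a nondegenerate critical
point on the slice. By the Morse lemma there are real coordinates $(x',x'')$ on the
slice in which
\[
\Im\cW=\Im\cW(P^0)+|x'|^2-|x''|^2 .
\]

\emph{Step 2: the M\"obius directions.} Let $M=\Re\sum\ka_iH_i$. Then $M$ is a linear
combination of the functions
\[
\log\Big(|p_j-p_{j'}|\sqrt{\rho_m(p_j)\rho_m(p_{j'})}\Big),
\]
where $p_j,p_{j'}$ belong to one piece. The coefficients are $2\ka_j$ for an annulus
and $\ka_j+\ka_{j'}-\ka_{j''}$ for a pair of pants, so they are positive. The argument
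of the logarithm is comparable to the chordal distance from $mp_j$ to $mp_{j'}$. If
$m\to\infty$, then two of the three points of any pair of pants collide. Hence
$M(m,P^0)\to-\infty$. Choose a regular value $M_0$ of $M(\cdot,P^0)$ below its
maximum. Then $Z=\{m:M(m,P^0)\geqslant M_0\}$ is a non-empty compact manifold with
boundary.

\emph{Step 3.} For small $r>0$ put
\[
\cB=Z\times\{|x'|\leqslant r\}\times\{|x''|\leqslant r\},\qquad
\theta=\frac\pi2-r^{3/2}-\Im\cW(P^0).
\]
Then $\mathcal G=e^M\cos\Theta$ with $\Theta=\frac\pi2-r^{3/2}+|x'|^2-|x''|^2$, and
\[
e^{-M}d\mathcal G=\cos\Theta\,dM-\sin\Theta\,d\Theta,\qquad
\cos\Theta=r^{3/2}+O(r^2)>0 .
\]
In a product metric, $\nabla\mathcal G$ points strictly inwards on the faces
$m\in\partial Z$ and $|x'|=r$, and strictly outwards on the face $|x''|=r$. The same
is true for every $C^1$-close function. If all its ascending gradient lines left
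$\cB$, the exit map would retract $\cB$ onto the face $|x''|=r$. A disc would then
retract onto its boundary, which is impossible. So some gradient line stays in $\cB$,
and it accumulates at a critical point.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:glue}

We use the pants decomposition and the numbers $K_i$ of \S\ref{ss:conf}. Let
$\ph=\ph_k$ be as in Section \ref{s:qd}, with $k$ large and $\ka$ close to $\ka^0$.
The precise choice is made in \S\ref{ss:end}. Until then $k$ is fixed, constants may
depend on it, and $\nu\to\infty$ along the sequence of Lemma \ref{l:round}. Put
\[
\la=e^{-\nu d},\qquad\delta=d/10 .
\]

We use the cylinders and flat coordinates of $\ph^\nu$, which converge to those of
$\ph$. The necks are placed at half the height of $C_i$ if $K_i=1$, and at one
quarter and three quarters of the height if $K_i=2$. At a neck $n$ choose $z=x+iy$
so that the neck is $\{y=0\}$ and the positive piece lies in $\{y<0\}$. Let
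$S_n=\{|y|\leqslant\delta\}$, and let $\Si_v$ be the piece $v$ with the interiors of
these strips removed. Each $\Si_v$ has a global holomorphic coordinate $s$: that of
\eqref{eq:pants} for a pair of pants, and the flat one for an annulus.

The parameters of the construction are $(m,P)$ near $\cB$ and
$q=e^\omega(\ph+\chi)$, with $\omega$ bounded and $|\chi/\ph|\leqslant\frac12$ at
distance at least $d/2$ from the critical graph. We look for a map into
$(S^2,m^*h)$ with Hopf differential
\[
\tilde q=\nu^2\la^2q .
\]
We call a quantity \emph{negligible} if it is $O(e^{-c\nu})$ for some $c>0$. All
error terms below are smooth functions of the parameters and of the unknowns, and
the stated bounds are uniform on bounded sets. They also hold for derivatives with
respect to these variables. Indeed the errors are composed of linear operators whose
norms we estimate and of smooth functions acting on Sobolev algebras, and
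differentiating a negligible term costs at most a power of $\nu$.

\subsection{Construction on the pieces}
Let $f_v$ be the holomorphic map on the piece $v$ defined as follows. Its end values
$p_j$ are the points $P_n$ if $\ep_v=1$, and the points $\ov{P_n}$ if $\ep_v=-1$. For a
pair of pants, $f_v$ is the function of Lemma \ref{l:pants} followed by the M\"obius
map taking $0,1,\infty$ to the end values. For an annulus,
$f_v=(p_1+\zeta p_2)/(1+\zeta)$, where $\zeta=e^{i\nu s}$ has modulus one on the central
circle. On $\{|y|\leqslant2\delta\}$, the two maps adjacent to the neck $n$ are
\begin{equation}\label{eq:ends}
P_n+\la\exp\big(i\nu z+b_n^++o(1)\big),\qquad
\ov{P_n}+\la\exp\big(-i\nu z+b_n^-+o(1)\big),
\end{equation}
after passing to a subsequence. Here
\[
b_n^+=\log a_n^++c_n^+,\qquad b_n^-=\ov{\log a_n^-}+c_n^-,
\]
and the constants $c_n^\pm$ do not depend on the parameters. By Lemmas \ref{l:round}
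and \ref{l:pants},
\begin{equation}\label{eq:ci}
\sum_{n\subset C_i}(c_n^++c_n^-)=c_i-\eta_i ,
\end{equation}
where $|\Re c_i|$ is bounded \emph{independently of $k$}. We are free to change each
$c_i$ by an element of $2\pi i\Z$.

For a vector field $V=V_v\in H^4(\Si_v)$ put $\Psi(s)=s+V(s)/\nu$. Define $u=f_v\circ\Psi$
on positive pieces and $u=\ov{f_v\circ\Psi}$ on negative ones. Let $\Lambda_v|ds|^2$ be
the pull-back of $m^*h$ by $f_v$, respectively $\ov{f_v}$. Then
$\Hopf(u)=\Lambda_v(\Psi)\Psi_s\ov{\Psi_{\bar s}}\,ds^2$. So $\Hopf(u)=\tilde q$ is
equivalent to
\begin{equation}\label{eq:piece}
V_{\bar s}=\nu\,\ov{\left(\frac{\tilde q}{\Lambda_v(\Psi)\Psi_s}\right)} .
\end{equation}

The right side is negligible in $H^3(\Si_v)$. To see this, note that
\[
\frac{(1+|f_v|^2)^2}{|f_v'|^2}
=\Big|\frac1{f_v'}\Big|^2+2\Big|\frac{f_v}{f_v'}\Big|^2+\Big|\frac{f_v^2}{f_v'}\Big|^2 .
\]
The three functions on the right are holomorphic, since $f_v$ has no critical
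points. By \eqref{eq:ends}, the sum is $O(\la^{-2}e^{-\nu\delta})$ on the circles at
distance $\delta/2$ from the necks. The maximum principle and Cauchy's estimates
give the same bound near $\Si_v$, with derivatives. The conformal factor of $m^*h$,
composed with $f_v$, has derivatives bounded by powers of $\nu$, by the last claim
of Lemma \ref{l:pants}. So $1/\Lambda_v$ and its derivatives are
$O(\nu^C\la^{-2}e^{-\nu\delta})$.

A solution of \eqref{eq:piece} gives a harmonic map on $\Si_v$. Indeed $u$ is a $C^2$
local diffeomorphism, and holomorphy of $\Hopf(u)$ says that the tension field is
orthogonal to the image of $du$.

\subsection{Construction on the necks}
We omit the index $n$. Let $\cO^3$ be the space of holomorphic functions in
$H^3(S)$. For $A^\pm\in\cO^3$ set
\[
\xi=i\nu\la\,e^{i\nu z+A^+},\qquad\zeta=-i\nu\la\,e^{-i\nu z+A^-}.
\]
Let $\xi_0,\zeta_0$ be their means over horizontal circles. Computing them on
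$y=\delta$ and $y=-\delta$ respectively, we find that both are
$O(\nu\la e^{-\nu\delta})$. Let $F,G$ be the primitives with mean zero of
$\xi-\xi_0$ and $\zeta-\zeta_0$, and put
\[
W_0=F+\ov G+i(\xi_0-\ov{\zeta_0})\,y,\qquad J=\tfrac12(\xi_0+\ov{\zeta_0}).
\]
Then $W_0$ is a harmonic function, with $(W_0)_z=\xi-J$ and
$\ov{(W_0)_{\bar z}}=\zeta-\ov J$.

We have $F=\la e^{i\nu z}\,Te^{A^+}$. Here $T$ multiplies the $j$-th Fourier mode by
$N/(N+j)$ for $j\neq-N$ and kills the mode $j=-N$, where $N$ is the integer $N_i$ of
the cylinder. For $p\in\cO^3$,
\begin{equation}\label{eq:T}
\|Tp\|_{H^4}\leqslant C\nu^2\|p\|_{H^3},\qquad
\sup_{-\delta\leqslant y\leqslant0}|Tp-p|\leqslant C\nu^{-1}\|p\|_{H^3}.
\end{equation}
For the second inequality use $|N/(N+j)-1|\leqslant2|j|/N$ when $j\geqslant-N/2$, and
note that the modes $j<-N/2$ are negligible on $\{y\leqslant0\}$. Statements about $G$
and about the upper boundary of $S$ follow from the symmetry
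\begin{equation}\label{eq:sym}
(z,W_0,A^+,A^-)\mapsto(-z,\ov{W_0},A^-,A^+).
\end{equation}

In particular $\|W_0\|_{H^4}\leqslant\nu^C\la^{9/10}$. The nonlinearity in the harmonic
map equation is quadratic in the gradient. So the contraction principle gives a
harmonic map $P+W\colon S\to(S^2,m^*h)$ with
\begin{equation}\label{eq:W1}
W=W_0\ \text{ on }\partial S,\qquad\|W-W_0\|_{H^4}\leqslant\nu^C\la^{9/5}.
\end{equation}
We set $u=P+W$ on $S$. With $\rho=\rho_m(P)$, the function
\[
R=\Hopf(u)/dz^2-\rho^2(\xi-J)(\zeta-\ov J)
\]
is holomorphic, and $\|R\|_{H^3}\leqslant\nu^C\la^{27/10}$. Identifying $\tilde q$ with
its coefficient in the coordinate $z$, we impose $\rho^2\xi\zeta=\tilde q-R$. We
write this equation as
\begin{equation}\label{eq:neck}
A^++A^-=\omega+\log\frac{\ph+\chi}{\ph^\nu}-\log\rho^2+\log\Big(1-\frac R{\tilde q}\Big).
\end{equation}
The last term is negligible in $\cO^3$. If \eqref{eq:neck} holds, then on $S$
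\begin{equation}\label{eq:defect}
\tilde q-\Hopf(u)=\rho^2\big(\ov J\xi+J\zeta-|J|^2\big)\,dz^2 .
\end{equation}

\subsection{Matching the boundary values}
On the circle $y=-\delta$ write the two boundary values of $u-P$ as
\[
\la e^{i\nu z+\al}\quad\text{(from the neck)},\qquad
\la e^{i\nu z+\tilde\al}\quad\text{(from the piece)}.
\]
By \eqref{eq:T} we can take $\al$ uniformly close to $A^+$. By \eqref{eq:ends} we can take
$\tilde\al=iV^z+b^++o(1)$ in $H^{7/2}$, where $V^z$ is the component of $V$ in the
coordinate $z$.

The operator $T$ is not close to the identity, so we rewrite the condition
$\al=\tilde\al$. Let $\Pi_+$ and $\Pi_-$ be the projections onto the Fourier modes
$j\geqslant0$ and $j<0$. Put $\mathsf D\al=\al+\log(1+\al_x/(i\nu))$. We impose
\begin{equation}\label{eq:match}
\Pi_-(\al-\tilde\al)=0,\qquad\Pi_+(\mathsf D\al-\mathsf D\tilde\al)=0 .
\end{equation}

On our circle $W_x=\xi+\ov\zeta-2J$, and the last two terms are smaller than the
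first by a factor $O(e^{-2\nu\delta})$. Hence $\mathsf D\al-A^+$ is negligible in
$H^{5/2}$. Together with \eqref{eq:T}, this shows that $\al_x$ is bounded. So is
$\tilde\al_x$. If \eqref{eq:match} holds, then $\beta=\al-\tilde\al$ has only modes
$j\geqslant0$, and
\[
\|\beta\|_{L^2}^2+\nu^{-2}\|\beta_x\|_{L^2}^2
\leqslant\|\beta+\beta_x/(i\nu)\|^2_{L^2}\leqslant C\nu^{-4}\|\beta_x\|_{L^2}^2 .
\]
Thus \eqref{eq:match} implies $\al=\tilde\al$.

Let $\mathcal E$ be the space of functions on the circle with norm
$\|\Pi_+\cdot\|_{H^{5/2}}+\|\Pi_-\cdot\|_{H^{7/2}}$. Condition \eqref{eq:match} is
equivalent to
\[
A^+-\tilde\al=\Pi_-(A^+-\al)+\Pi_+(A^+-\mathsf D\al)+\Pi_+(\mathsf D\tilde\al-\tilde\al).
\]
The second term on the right is negligible in $H^{5/2}$, and the third is $O(1/\nu)$ in
$H^{5/2}$. Up to a term which is negligible in $H^{7/2}$, the function $A^+-\al$ equals
$A^+-\log Te^{A^+}$. By \eqref{eq:T} the latter is holomorphic and $O(1/\nu)$ on
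$-\delta\leqslant y\leqslant0$. So its negative modes on $y=-\delta$ are $O(1/\nu)$ in
every Sobolev norm. Using \eqref{eq:sym} at the other boundary circle, we conclude
that the matching conditions have the form
\begin{equation}\label{eq:match2}
A^+-iV^z=b^++o(1)\ \text{ on }y=-\delta,\qquad
A^-+iV^z=b^-+o(1)\ \text{ on }y=\delta .
\end{equation}
The errors are measured in $\mathcal E$, which on $y=\delta$ is defined using the
coordinate $-z$.

\subsection{Solution of the equations}
Choose a space $\mathcal Z$ of tuples $(\mu_n)$ of trigonometric polynomials in $z$ on
the necks, such that $\sum_n\oint\mu_n\psi/\sqrt\ph$ is a perfect pairing between
$\mathcal Z$ and $Q$.

\begin{lemma}\label{l:lin}
Let $\mathsf g_v\in H^3(\Si_v)$, $L_n\in\cO^3$ and $E_n^\pm\in\mathcal E$. The system
\[
(V_v)_{\bar s}=\mathsf g_v,\qquad A_n^++A_n^-=L_n+\mu_n,\qquad
A_n^\pm\mp iV^z=E_n^\pm\ \text{ on }y=\mp\delta
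\]
has a unique solution $V_v\in H^4$, $A_n^\pm\in\cO^3$, $\mu\in\mathcal Z$. The solution
operator is bounded uniformly in $\nu$, and for $\psi\in Q$
\begin{equation}\label{eq:obs}
\sum_n\oint(L_n+\mu_n-E_n^+-E_n^-)\frac{\psi}{\sqrt{\ph^\nu}}=O(\|\mathsf g\|\,\|\psi\|),
\end{equation}
where each term is integrated over a circle on which it is defined.
\end{lemma}

\begin{proof}
Stokes' theorem for the $1$-forms $V_v\psi$ gives \eqref{eq:obs}, with a right side that
is an explicit linear function of $\mathsf g$. This identity determines $\mu$.

Remove $\mathsf g_v$ by extending it and applying the Cauchy transform. This changes
$E^\pm$ by functions in $H^{7/2}$. Remove $L+\mu$ by assigning its negative modes to
$A^+$ and its other modes to $A^-$. The function $\Pi_+E^+$ extends to an element of
$\cO^3$. Add it to $A^+$, subtract it from $A^-$, and treat $E^-$ symmetrically. What
remains on each boundary circle extends holomorphically, of class $H^4$, to a collar
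in the adjacent piece. Cut it off and absorb it in $V$.

We are left with an equation $\bar\partial V=\mathsf g'$ with smooth data for a vector field
on the closed surface $\Si$, where $A^\pm=\pm iV^z$ on the strips. By Serre duality the
obstruction lies in $Q^*$, and it vanishes by the choice of $\mu$. The solution is unique
because $\Si$ has no non-zero holomorphic vector field. The bounds are uniform since
the domains and coordinates converge as $\nu\to\infty$.
\end{proof}

Add $\mu_n$ to the right side of \eqref{eq:neck}. Then \eqref{eq:piece}, \eqref{eq:neck}
and \eqref{eq:match2} form the system of Lemma \ref{l:lin} with data
\[
\mathsf g=0,\qquad L=\omega+\log(1+\chi/\ph)-\log\rho^2,\qquad E^\pm=b^\pm,
\]
perturbed by a smooth map which tends to zero in $C^1$ on bounded sets. The contraction
principle gives a solution $(V,A^\pm,\mu)$. It depends smoothly on the parameters and is
bounded together with its first derivatives.

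By \eqref{eq:obs}, \eqref{eq:H} and \eqref{eq:ci}, the equation $\mu=0$ is
\eqref{eq:q} with $H$ replaced by $H(m,P)+c$, up to an error which is $o(1)$ in $C^1$.
By Lemma \ref{l:q} we can solve it for $(\omega,\chi)$, and
\begin{equation}\label{eq:qsol}
\omega=\omega(H(m,P)+c)+o(1),\qquad\chi=\chi(H(m,P)+c)+o(1)\qquad\text{in }C^1(\cB).
\end{equation}
We have obtained a smooth family of continuous maps
$u_{m,P}=m\circ u\colon\Si\to(S^2,h)$ which are harmonic on every $\Si_v$ and on every
$S_n$.

The map $u$ is homotopic to the map assembled from the $f_v$ and $\ov{f_v}$ by collapsing
each neck to $P_n$. The degree of $f_v$ is $\frac12(\sum_jN_j-1)$ for a pair of pants and
$\frac12\sum_jN_j$ for an annulus. Every neck separates pieces of opposite signs, so
the $N_j$ cancel, and \eqref{eq:signs} gives
\begin{equation}\label{eq:deg}
\deg u_{m,P}=\sum_v\ep_v\deg f_v=-\frac12\sum_{\text{pants}}\ep_v=D .
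\end{equation}

\subsection{The reduced energy}

\begin{proposition}\label{p:crit}
For large $\nu$, if $(m,P)\in\cB$ is a critical point of $(m,P)\mapsto E(u_{m,P})$, then
$u_{m,P}$ is a smooth harmonic map with Hopf differential $\tilde q$.
\end{proposition}

\begin{proof}
Near the circle $y=-\delta$ let $P+\tilde W$ be the map on the piece, and put
$\Delta=\tilde W_{\bar z}-W_{\bar z}$ on that circle. The tangential derivatives agree, so
$\tilde W_z=W_z-\Delta$. By \eqref{eq:defect},
\[
\rho_m^2(u)\big(\tilde W_z\ov\Delta-\Delta\,\ov{W_{\bar z}}\big)
=\rho^2\big(\ov J\xi+J\zeta-|J|^2\big).
\]
Here $\tilde W_z=\xi(1+o(1))$, while $W_{\bar z}$, $\zeta$ and $J$ are $o(|\xi|)$. Hence
$\Delta=J+o(|J|)$. As $y$ increases through $-\delta$, the derivative $u_y$ therefore
jumps by $2i\Delta=2iJ+o(|J|)$. On $y=\delta$ the term $J\zeta$ dominates. There we find
$\tilde W_z-W_z=J+o(|J|)$, and the jump is again $2iJ+o(|J|)$.

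Consider a variation of $(m,P)$. Let $\dot p_n$ be the velocity of the point $mP_n$,
pulled back by $m$. These vectors can be prescribed arbitrarily. Since $W$ and its
derivatives in the parameters are negligible, the variation of the map on
$\partial S_n$ is $\dot p_n+o(|\dot p|)$. The first variation formula gives
\[
\dot E=-\sum_n\rho_m^2(P_n)\,\ell_n\Re\big(4iJ_n\ov{\dot p_n}\big)+o(|J||\dot p|),
\]
where $\ell_n$ is the length of the neck. Taking $\dot p_n=iJ_n$, we see that $J=0$ at a
critical point. Then all jumps vanish. So $u$ is $C^1$ and weakly harmonic, and
therefore smooth.
\end{proof}

\begin{proposition}\label{p:energy}
In $C^1(\cB)$ we have
\[
E(u_{m,P})=\operatorname{Area}(S^2,h)\sum_v\deg f_v
-\frac{\nu\la^2}{d}\big(\Re e^\omega+o(1)\big).
\]
\end{proposition}

\begin{proof}
Cut $\Si$ along the circles $y=0$. On a positive piece, the energy is the integral of the
pulled-back area form plus $2\int\rho_m^2(u)|u_{\bar z}|^2$. By Stokes' theorem, the first
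term is $\operatorname{Area}(S^2,h)\deg f_v$ minus the areas $\mathsf a_n$ enclosed, with
multiplicity, by the small curves $u|_{y=0}$ near the points $P_n$. By \eqref{eq:T} and
\eqref{eq:W1},
\[
\mathsf a_n=\frac{\rho^2}2\Im\oint\ov W\,W_x\,dx+O(\la^2)
=\frac{\nu\la^2\rho^2}2\oint\big|e^{A^+}+\ov{e^{A^-}}\big|^2dx+O(\la^2),
\]
with integrals over $y=0$.

The contribution of $\Si_v$ to the second term is at most
$C\int|\tilde q|^2/\Lambda_v(\Psi)$, which is $\la^2$ times a negligible quantity. The
contribution of the half strip $-\delta\leqslant y\leqslant0$ is
\[
2\rho^2\int_{-\delta}^0\oint|\zeta|^2\,dx\,dy+O(\la^2)
=\nu\la^2\rho^2\oint\big|e^{A^-}\big|^2dx+O(\la^2).
\]
By \eqref{eq:sym}, the negative side of the neck gives the same expressions with $A^+$
and $A^-$ exchanged. So the total contribution of a neck in $C_i$ is
\[
-2\nu\la^2\rho^2\Re\oint e^{A^++A^-}dx+O(\la^2)=-2\nu\la^2\big(\Re\tau_i(q)+o(1)\big),
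\]
by \eqref{eq:neck}. Finally $2d\sum K_i\tau_i(q)=\langle q\rangle=e^\omega$. The unknowns
have bounded derivatives in $(m,P)$, so these estimates hold in $C^1(\cB)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:main}}\label{ss:end}
Let $\ph_*\in Q$ be a unit vector. We make our choices in the following order.

First take $\ka^0$, $\cB$ and $\theta$ as in Proposition \ref{p:block}, and fix a small
$\ep>0$. Since $\ka_1^0/\ka_2^0$ is irrational, there are a neighbourhood $U$ of $\ka^0$
and a constant $C_0$ with the following property. For $\ka\in U$, any real numbers
$\Im c_i$ can be changed by multiples of $2\pi$ so that
\begin{equation}\label{eq:tune}
|\Im c_i|\leqslant C_0,\qquad\Big|\sum\ka_i\Im c_i-\theta\Big|<\ep .
\end{equation}
We may assume that $U$ has diameter less than $\ep$.

Next we choose $\sigma$. The projective measured foliations whose normalized intersection
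numbers with the $\gamma_i$ lie in $U$ form a non-empty open set. The mapping class group
acts minimally on projective measured foliations, and simple closed curves are dense
among them \cite{flp}. So we may replace $\{\gamma_i\}$ by its image under a mapping class,
and then use Lemma \ref{l:B}, to find $\sigma$ as in Section \ref{s:qd} with
\[
\Big(\iota_i\big/\sum K_j\iota_j\Big)_i\in U,\qquad\|i\ph_\sigma-\ph_*\|<\ep .
\]

Then we take $k$ large, so that $\ka\in U$, and we choose the constants in \eqref{eq:ci}
to satisfy \eqref{eq:tune}. The vectors $H(m,P)+c$ lie in a ball independent of $k$. So
Lemma \ref{l:q} applies and shows that
\[
e^{-\sum\ka_i\Re c_i}\,\Re e^{\omega(H+c)}=\mathcal G+O(\ep)+O(1/k)
\qquad\text{in }C^1(\cB),
\]
where the constant in $O(\ep)$ depends only on $\cB$. We fix $\ep$, and then $k$, so that
this error is less than half of what Proposition \ref{p:block} allows.

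Finally let $\nu\to\infty$. By \eqref{eq:qsol} and Propositions \ref{p:energy} and
\ref{p:block}, the function $E(u_{m,P})$ has a critical point in $\cB$ for all large $\nu$
in our sequence. By Proposition \ref{p:crit} and \eqref{eq:deg}, it gives a harmonic map
of degree $D$. The energies of these maps tend to infinity by Proposition
\ref{p:energy}. Their Hopf differentials $\nu^2\la^2e^\omega(\ph+\chi)$ are non-zero and
tend to zero. Their directions are as close to $\ph_*$ as we wish, because $\Im\omega$ is
close to $\pi/2$ and $\ph+\chi$ is close to $\ph_\sigma$. A diagonal sequence has all the
required properties. \qed

\section{Proof of Theorem \ref{t:class}}

If $\pi_2(N)=0$, every class contains a minimizer \cite{lem1}, \cite{su}. So let $N$ be
$S^2$ or $\R\bP^2$.

Suppose first that the class lifts to $S^2$, with degree $D$. Constant maps settle
$D=0$, and Theorem \ref{t:main} settles $0<|D|\leqslant g-1$. For $|D|\geqslant\max(g,1)$,
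Theorem \ref{t:ew} shows that a harmonic representative exists if and only if $\Si$ has a
meromorphic function of degree $|D|$. The answer to this question is classical, see
\cite{acgh}. Such a function exists in every degree at least $g+1$, since a general line
bundle of that degree has no base points. If $g\geqslant3$ and $\Si$ is not hyperelliptic,
projection of the canonical curve from $g-2$ general points on it has degree $g$. If $\Si$
is hyperelliptic and $g\geqslant2$, every function of degree at most $g$ factors through the
hyperelliptic map, so degree $g$ occurs exactly when $g$ is even. A torus has no function
of degree one. This gives the exceptions in the statement.

It remains to consider maps to $\R\bP^2$ which induce a given non-trivial homomorphism of
fundamental groups. This case yields to minimization; compare Jost \cite{jost2}. We recall
the argument. The relevant twisted cohomology group $H^2(\Si;\pi_2)$ is $\Z/2$. So there
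are at most two homotopy classes, and they differ by the insertion of a sphere of degree
$\pm1$. Let $E_1\leqslant E_2$ be their infimal energies and let $\mathsf A$ be the area of
the covering sphere. By \cite{su}, either the infimum $E_j$ is attained, or a bubble forms
and $E_j\geqslant E_1+\mathsf A$. Hence $E_1$ is attained, by a non-constant map. Into a
non-constant map one can insert a sphere of degree $1$ or $-1$ at an energy cost strictly
less than $\mathsf A$; see \cite{bc} for the round metric and \cite{jost1} in general. Thus
$E_2<E_1+\mathsf A$, and $E_2$ is attained as well. \qed

\end{document}
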